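\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}

\title{Persistent Invariant Circles are KAM Circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which irrational invariant circles of a smooth exact twist map survive all $C^3$-small perturbations. They are exactly the smooth circles on which the map is smoothly conjugate to a rotation of constant type. The map may be arbitrarily far from integrable. We also prove that an invariant circle of any twist map can be destroyed by a $C^r$-small perturbation once the Diophantine exponent of its rotation number exceeds $(r+1)/2$. This solves a problem posed by Mather in 1988.
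\end{abstract}

\maketitle

\section{Introduction}

\subsection{Organization of the Paper}
\emph{Can an invariant circle be robust for a reason that KAM theory does not see?}

A KAM theorem continues a smooth invariant circle along a family of maps for as long as the circle stays smooth. It says nothing about what comes next. Conceivably the circle loses its smoothness and then survives as a rough curve throughout an open set of maps. In that case no improvement of a KAM scheme could reach the true threshold of existence. We show that this does not happen for twist maps in the $C^3$ topology, which is the critical topology for Moser's twist theorem.

Section \ref{Model} explains the mechanism on a model. Section \ref{Quant} proves a distortion estimate valid on every invariant circle, however rough. Section \ref{Pers} derives metric and arithmetic restrictions from persistence, and Section \ref{Reg} shows that these restrictions force smoothness. Appendix \ref{App} treats the opposite implication, which is essentially due to Herman.

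We first fix the setting. For $2\le k\le\infty$, let $\G^k$ be the set of $S\in C^k(\R^2)$ such that
$$
S(x+1,y+1)=S(x,y),\qquad \inf(-\partial_1\partial_2S)>0,
$$
and whose derivatives of order between $2$ and $k$ are bounded and uniformly continuous. Such an $S$ generates an exact twist map $F$ of $\T\times\R$, $\T=\R/\Z$, by
$$
F\big(x,-\partial_1S(x,y)\big)=\big(y,\partial_2S(x,y)\big).
$$
The $C^{r+1}$ topology on generating functions corresponds to the $C^r$ topology on maps.

Throughout, $\omega$ is irrational, with convergents $p_n/q_n$. Its \emph{Diophantine exponent} is $\limsup\log q_{n+1}/\log q_n$, and $\omega$ is \emph{Diophantine} if this is finite. It is of \emph{constant type} if $|\omega-p/q|\ge cq^{-2}$ for some $c>0$ and all $p/q$.

An \emph{$\omega$-circle} is the graph of a continuous function $\psi:\T\to\R$ such that $F(x,\psi(x))=(g(x),\psi(g(x)))$, where the lifted circle homeomorphism $g$ has rotation number $\omega$. By Birkhoff's theorem every essential invariant curve is a graph. A \emph{hull function} of the circle is a strictly increasing, possibly discontinuous, function $\phi$ with
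$$
\phi(\theta+1)=\phi(\theta)+1,\qquad g(\phi(\theta))=\phi(\theta+\omega).
$$
One always exists: invert Poincar\'e's semi-conjugacy. We speak of a \emph{KAM circle} if $\omega$ is Diophantine and $\phi$ is a $C^\infty$ diffeomorphism. If $S$ is smooth, so are $g$ and $\psi$ in that case.

\begin{definition}\label{Def}
Let $r\ge3$ be an integer. We say that $S$ is \emph{$C^r$-persistent at $\omega$} if there is $\eps\in(0,1]$ such that $S(x,y)+W(x)$ has an $\omega$-circle for every $W\in C^\infty(\T)$ with $|W|_{C^{r+1}}\le\eps$.
\end{definition}

The perturbed map is $F(x,p+W'(x))$. Thus only $C^r$-small kicks are tested, and no regularity is asked of the surviving circles.

\begin{theorem}[Classification of Persistent Circles]\label{Thm1}
Let $S\in\G^\infty$ and let $\omega$ be irrational. The following are equivalent.
\begin{enumerate}
\item[(i)] $S$ is $C^3$-persistent at $\omega$.
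\item[(ii)] $\omega$ is of constant type, and $S$ has a KAM circle of rotation number $\omega$.
\item[(iii)] Every $\tilde S\in\G^4$ with $|\tilde S-S|_{C^4}$ small enough has an $\omega$-circle.
\end{enumerate}
\end{theorem}

The new implication is (i)$\Rightarrow$(ii). It gives a global picture for the golden mean, and for every other number of constant type.

\begin{corollary}[Generic Dichotomy]\label{Cor}
Let $\omega$ be of constant type. There is an open and dense subset of $\G^4$ whose smooth elements have either a KAM circle of rotation number $\omega$ or no $\omega$-circle at all. If $S\in\G^\infty$ has an $\omega$-circle that is not a KAM circle, then $S+W$ has no $\omega$-circle for some trigonometric polynomials $W$ with arbitrarily small $|W|_{C^4}$.
\end{corollary}

The proof passes through a regularity criterion, which holds for almost every rotation number. Put $\alpha_n=|q_n\omega-p_n|/|q_{n-1}\omega-p_{n-1}|$. Following \cite{AK}, call $\omega$ \emph{recurrent Diophantine} if there are $\gamma,\tau>0$ such that infinitely many $\alpha_n$ satisfy
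\begin{equation}\label{Dio}
\operatorname{dist}(k\alpha,\Z)\ge\gamma|k|^{-\tau},\qquad k\in\Z\setminus\{0\}.
\end{equation}
These numbers have full measure and include those of constant type.

\begin{theorem}[Regularity Criterion]\label{Thm2}
Let $S\in\G^\infty$ and let $\omega$ be recurrent Diophantine. An $\omega$-circle is a KAM circle if and only if its hull function is absolutely continuous and
\begin{equation}\label{Crit}
\int_\T(\phi')^4\,d\theta+\int_\T(\phi')^{-2}\,d\theta<\infty .
\end{equation}
\end{theorem}

Our last result concerns all the stronger topologies.

\begin{theorem}[Persistence in Higher Regularity]\label{Thm3}
Suppose $S\in\G^2$ is $C^r$-persistent at $\omega$. Then
$$
q_{n+1}\le Cq_n^{(r+1)/2}\log q_n\qquad\text{for all large }n,
$$
so the Diophantine exponent of $\omega$ is at most $(r+1)/2$. Moreover $\phi$ is a homeomorphism, and both $\phi$ and $\phi^{-1}$ are H\"older continuous.
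\end{theorem}

\subsection{A Brief Review of History}
Moser \cite{Mo} proved that Diophantine circles of an integrable twist map survive small perturbations. Smallness in $C^r$ with $r>2\tau+1$ suffices when the Diophantine exponent is $\tau$ \cite{Ru}. For constant type, Herman reached $C^3$ \cite{H2}, and he showed that $C^{3-\eps}$ never suffices \cite{H1}. Another approach is due to Katznelson and Ornstein \cite{KO}; see also \cite{LW}. Destruction theorems for integrable systems in other topologies and dimensions are proved in \cite{Fo,CW,Wa}.

Much less is known far from integrability. Mather \cite{Ma} showed that, for any smooth twist map, a circle with Liouville rotation number can be destroyed by a $C^\infty$-small perturbation. He introduced the infimum $\gamma(r)$ of the exponents beyond which $C^r$-small perturbations suffice for every smooth twist map. His proof gives $\gamma(r)=O(r^2)$, and he asked for the true order of growth \cite[p.~212]{Ma}. The nearly integrable case is discussed in \cite{Wa}, where the general case is recorded as open. Theorem \ref{Thm3} and the twist theorem give
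$$
\frac{r-1}{2}\le\gamma(r)\le\frac{r+1}{2},
$$
which solves this problem.

A second question of Mather, see \cite[Section 3.1]{MY}, is whether a non-smooth invariant curve of a smooth twist map can always be destroyed by a $C^\infty$-small perturbation. Such curves exist with rotation number of constant type \cite{H1,Wa}. Theorem \ref{Thm1} gives a positive answer for irrational curves with $C^3$ in place of $C^\infty$. Theorem \ref{Thm3} gives a positive answer in $C^\infty$ unless the curve is bi-H\"older conjugate to a Diophantine rotation. We do not settle the remaining case in $C^\infty$.

The numerical work of Greene \cite{Gr} and the renormalization picture of MacKay \cite{Mac} suggest that circles lose their smoothness just when they are about to disappear. For the standard map, computer-assisted proofs confine the two events to a short interval of parameters \cite{FHL,MP}. Calleja and de la Llave \cite{CL} showed that loss of smoothness is signalled by the blow-up of Sobolev norms of high order. Alazard and Shao \cite{AS} reduced KAM conjugacy equations to standard fixed point problems, partly in the hope of reaching perturbations of realistic size and of learning about non-existence. Their discussion prompted the question above, although our method is different.

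Several ideas below are borrowed. Destroying a circle by bumps supported between ordered orbits goes back to \cite{Ma,Fo}. An a priori inequality involving fourth derivatives of the generating function underlies \cite{H2}, and Lemma \ref{Curv} is a dual form of it. The passage from an integrable conjugacy to convergence of renormalization is modelled on the argument of Avila and Krikorian for linear cocycles \cite{AK}.

\subsection{Notation and Convention}
We write $f_\pm=f(\cdot\pm\omega)$. Integrals without a domain are over $\T$. For an interval $Q$, $\Lambda Q$ is the concentric interval $\Lambda$ times as long. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $r$, on $\inf(-\partial_1\partial_2S)$ and on bounds for the derivatives of $S$. In Sections \ref{Quant} and \ref{Pers} only derivatives of order $2$ to $4$ enter.

We use two classical statements of KAM theory in the $C^\infty$ category; see \cite{Mo,Bo,SZ}.
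\begin{enumerate}
\item[(K1)] Given $\gamma,\tau,d>0$, there is a $C^\infty$ neighbourhood $\mathcal U$ of zero with the following property. Let $\alpha$ satisfy \eqref{Dio}, and let $B:\T\times[-d,d]\to\T\times\R$ differ from $(Y,Q)\mapsto(Y+\alpha+Q,Q)$ by an element of $\mathcal U$. If every essential curve meets its image, then $B$ has a smooth invariant graph on which it is smoothly conjugate to the translation by $\alpha$.
\item[(K2)] In a smooth family $S_t\in\G^\infty$, a KAM circle persists for nearby $t$. Its hull function depends continuously on $t$ in the $C^\infty$ topology.
\end{enumerate}

\section{Frenkel--Kontorova Chain as Illustrative Model}\label{Model}
This section is heuristic and is not used in the proofs. Take $S=\frac12(y-x)^2+V(x)$. Consider two orbits $x_j<x_j+w_j$ on an invariant circle, for as long as the intervals between them remain disjoint modulo $1$.

A path can move from one orbit to the other by covering a fraction $t_j$ of the distance at time $j$. This should cost about $\sum w_j^2t_j^2$ in action, and the minimum under $\sum t_j=1$ is $(\sum w_j^{-2})^{-1}$. On the other hand, a potential of size $\eps$ in $C^4$ can have a bump of height about $\eps w_j^4$ in the $j$-th interval. If the perturbed map has a circle, a minimizing orbit passes through every point, including the top of a bump. This is absurd if going round the bumps is much cheaper. So persistence should imply
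\begin{equation}\label{Heur}
\sum w_j^4\cdot\sum w_j^{-2}\le C_\eps .
\end{equation}
When $w_j\approx\rho\,\phi'(\theta+j\omega)$ and there are about $1/\rho$ terms, this is \eqref{Crit}.

The same product controls the nonlinearity of the map. The action of $x+f$ contains the cubic term $\frac16\sum V'''(x_j)f_j^3$, which is far too large if estimated termwise. But neither $x+f$ nor $x-f$ has smaller action than $x$. Hence the cubic term is bounded by the quadratic term plus $C\sum f_j^4$. Consequently \eqref{Heur} says that the return maps have bounded nonlinearity, which is what renormalization requires.

There is a circularity to overcome. The crossing cost is $(\sum w_j^{-2})^{-1}$ only when the distortion is bounded, and bounded distortion is itself derived from \eqref{Heur}. Proposition \ref{Main} resolves this.

\section{Quantitative Action and Distortion Estimates}\label{Quant}

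\subsection{Reduced Action}\label{Reduced}
The facts in this subsection are standard; compare \cite{MF}. Let $S\in\G^2$ have an $\omega$-circle. Invariance means
\begin{equation}\label{EL}
\psi(x)=-\partial_1S(x,g(x))=\partial_2S(g^{-1}(x),x).
\end{equation}
Subtract this identity at two points and use the twist condition and the monotonicity of $g$. It follows that $g$, $g^{-1}$ and $\psi$ are $C$-Lipschitz. Also $|g(x)-x-\omega|\le1$. By the Arzel\`a--Ascoli theorem, having an $\omega$-circle is a closed condition in $\G^2$.

Let $u'=\psi$. By \eqref{EL}, $S(x,g(x))+u(x)-u(g(x))$ equals a constant $S_*$. The \emph{reduced action} is
$$
R(x,y)=S(x,y)+u(x)-u(y)-S_* .
$$
Since $\partial_2R(x,y)=\partial_2S(x,y)-\partial_2S(g^{-1}(y),y)$, we have
\begin{equation}\label{Rquad}
c|y-g(x)|^2\le R(x,y)\le C|y-g(x)|^2 .
\end{equation}
The \emph{$R$-cost} of a finite path $(z_j)$ is $\sum R(z_j,z_{j+1})$.

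Suppose $S+W$ also has an $\omega$-circle, with associated objects $\tilde g,\tilde\phi,\tilde u,\tilde R$. With $v=\tilde u-u$,
\begin{equation}\label{Cobd}
\tilde R(x,y)=R(x,y)+W+v(x)-v(y)-\mathrm{const},
\end{equation}
and $v(x+1)-v(x)$ is constant. Therefore $R+W-\tilde R$ has the same mean value $\ell$ along every sequence with $z_j-j\omega$ bounded. Likewise $\int(R+W-\tilde R)(\eta,\eta_+)=\ell$ whenever $\eta-\mathrm{id}$ is bounded and periodic. As $\tilde R\ge0$, with equality on orbits of $\tilde g$, we get
\begin{equation}\label{Min}
\ell=\int(R+W)(\tilde\phi,\tilde\phi_+)\le\int(R+W)(\eta,\eta_+).
\end{equation}
In particular $\ell\ge0$ when $W\ge0$.

\subsection{A Koebe Lemma for Invariant Circles}
A \emph{tube} is a sequence of intervals $I_j=g^j(I_0)=[x_j,x_j+w_j]$, $j\in\Z$, with $0<w_j\le1$. We attach to it an \emph{intrinsic time} $s_j$ and a \emph{mass} $\m$ on $\R$:
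$$
s_0=0,\qquad s_{j+1}-s_j=\frac1{w_jw_{j+1}},\qquad \m(Q)=\sum_{j:\,s_j\in Q}w_j^4 .
$$
The intervals $[s_j,s_{j+1}]$ are the \emph{steps}. Consecutive widths are comparable, and so are consecutive steps. The tube has \emph{distortion at most $\Delta$} on a set of indices if, for any $i,j$ in this set and any interval $J\subset I_i$,
$$
|g^{j-i}(J)|/w_j\le\Delta|J|/w_i .
$$
A tube contained in it then has distortion at most $\Delta^2$ there.

\begin{lemma}[Distortion]\label{Koebe}
Let $S\in\G^4$. There are an integer $\Lambda\ge3$ and a constant $C$ with the following property. If an interval $Q$ satisfies $|Q|\,\m(\Lambda Q)\le1$, then the tube has distortion at most $C$ on $\{j:s_j\in Q\}$.
\end{lemma}

\begin{proof}
For finitely supported sequences $f,h$ and any sequence $z$, put
$$
\A(f)=\sum_jR(x_j+f_j,x_{j+1}+f_{j+1}),\qquad
H_z[h]=\sum_jD^2S(z_j,z_{j+1})\big[(h_j,h_{j+1})^{2}\big].
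$$
The terms in $u$ telescope, so $\A$ is of class $C^4$ and $D^2\A(f)=H_{x+f}$. Moreover $\A\ge0=\A(0)$. Hence $H_x\ge0$, and likewise $H_y\ge0$ for every orbit $y$ of $g$. Taylor's formula gives
$$
\A(f)\le\A(f)+\A(-f)\le H_x[f]+C\|f\|_4^4,
$$
$$
H_{x+f}[h]\le\A(f+h)+\A(f-h)-2\A(f)+C\|h\|_4^4 .
$$
Drop $-2\A(f)$ and apply the first inequality to $f\pm h$. This yields
\begin{equation}\label{K1}
H_{x+f}[h]\le2H_x[f]+2H_x[h]+C\|f\|_4^4+C\|h\|_4^4 .
\end{equation}

For two orbits $y<y'$ of $g$, let $d=y'-y$ and $H_{y,y'}=\int_0^1H_{y+td}\,dt$. Subtracting \eqref{EL} along the two orbits shows that the Jacobi matrix of $H_{y,y'}$ annihilates $d$. Summation by parts gives, for finitely supported $\eta$,
\begin{equation}\label{K2}
H_{y,y'}[d\eta]=\sum_jb_jd_jd_{j+1}(\eta_{j+1}-\eta_j)^2,\qquad c\le b_j\le C .
\end{equation}
By the trapezoid rule, $H_y[h]+H_{y'}[h]\le2H_{y,y'}[h]+C\sum d_j^2h_j^2$. Take $y=x$ and drop $H_{y'}\ge0$. For every orbit $y'$ in the tube and $0\le\eta\le1$, we obtain
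\begin{equation}\label{K3}
H_x[(y'-x)\eta]\le C\sum_j\frac{(\eta_{j+1}-\eta_j)^2}{s_{j+1}-s_j}+C\sum_jw_j^4\eta_j^2 .
\end{equation}

We may assume that $Q$ contains two of the $s_j$. Then every step meeting $3Q$ has length at most $C|Q|$. Choose $\Lambda$ so that all these steps lie in $\frac\Lambda3Q$. Let $\eta_j$ and $\eta^*_j$ be the values at $s_j$ of two trapezoidal cutoffs. The first equals $1$ on $Q$ and vanishes outside $3Q$; the second equals $1$ on $\frac\Lambda3Q$ and vanishes outside $\Lambda Q$. For both, the right side of \eqref{K3} is at most $C/|Q|$.

Let $y<y'$ be orbits in the tube. Apply \eqref{K1} with $h=w\eta$ and $f=\eta^*(y+td-x)$, $0\le t\le1$. Here $H_{x+f}[h]=H_{y+td}[h]$. By \eqref{K3} and the convexity of $H_x$, every term on the right of \eqref{K1} is at most $C/|Q|$. Hence $H_{y,y'}[w\eta]\le C/|Q|$. With $e_j=d_j/w_j$, formula \eqref{K2} gives
$$
\sum_{s_j,s_{j+1}\in Q}\frac1{s_{j+1}-s_j}\,\frac{(e_{j+1}-e_j)^2}{e_je_{j+1}}\le\frac C{|Q|}.
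$$
Since $|\log(a/b)|\le|a-b|/\sqrt{ab}$, the Cauchy--Schwarz inequality bounds the variation of $\log e_j$ on $Q$ by $C$.
\end{proof}

For $i<k$, the \emph{steering cost} $\E[i,k]$ is the least number such that every point of $I_i$ can be joined to every point of $I_k$ by a path $z_j\in I_j$ with $R$-cost at most $\E[i,k]$. It does not increase when $[i,k]$ is enlarged. By \eqref{Rquad},
\begin{equation}\label{Jump}
\E[j,j+1]\le Cw_j^2 .
\end{equation}
If the distortion on $[i,k]$ is at most $\Delta$, then
\begin{equation}\label{Steer}
\E[i,k]\le C\Delta^2/(s_k-s_i).
\end{equation}
Indeed, to join $y\in I_i$ to $g^{k-i}(y')$, take $z_j=g^{j-i}(y+t_j(y'-y))$ with $t_j=(s_j-s_i)/(s_k-s_i)$. Then $|z_{j+1}-g(z_j)|\le\Delta w_{j+1}(t_{j+1}-t_j)$, and we sum the squares.

\section{Consequences of Persistence}\label{Pers}

\subsection{Surgery in a Tower}
A piece $I_0,\dots,I_N$ of a tube is a \emph{tower} if these intervals have disjoint interiors modulo $1$, and the interval $\phi^{-1}(\operatorname{int}I_0)$ has positive length. Given indices $0<i'<i\le k<k'<N$, we write
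\begin{equation}\label{Flank}
E=\max\big(\E[0,i'],\ \E[i',i],\ \E[k,k'],\ \E[k',N]\big).
\end{equation}

\begin{lemma}[Surgery]\label{Surgery}
Let $W\ge0$ be a function on $\T$ with $|W|_{C^2}\le1$, supported in the union of the interiors of $I_i,\dots,I_k$. Suppose $S+W$ has an $\omega$-circle. Then every point of $I_i$ is the initial point of a path $z_j\in I_j$, $i\le j\le k$, with
$$
\sum_{i\le j<k}R(z_j,z_{j+1})+\sum_{i\le j\le k}W(z_j)\le CE .
$$
\end{lemma}

\begin{proof}
Let $D$ and $D'$ be the $\tilde R$-costs of the left and right sides of the tower between times $i'$ and $k'$. We first show that $D,D'\le2E$.

Take an orbit $\phi(\theta+j\omega)$ starting in $\operatorname{int}I_0$. It returns there with some frequency $\rho>0$, and its returns are more than $N$ apart. Modify each passage through the tower as follows: steer to the left side during $[0,i']$, follow that side until time $k'$, and steer back to the orbit during $[k',N]$. The new sequence avoids the support of $W$, and its upper mean $R$-cost is at most $2\rho E$. Since $\ell\ge0$, its upper mean $\tilde R$-cost is also at most $2\rho E$. The latter is at least $\rho D$, so $D\le2E$. The same argument applies to $D'$.

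Now let $y_j$ be the orbit of $\tilde g$ passing through the given point at time $i$. Let $z_j$ be the point of $I_j$ nearest to $y_j$. As $\tilde g$ is increasing, $\tilde g(z_j)$ is the point of $\tilde g(I_j)$ nearest to $y_{j+1}$. Thus $|z_{j+1}-\tilde g(z_j)|$ is at most the larger distance between corresponding endpoints of $I_{j+1}$ and $\tilde g(I_j)$. By \eqref{Rquad} for $\tilde R$, the $\tilde R$-cost of $z$ on $[i',k']$ is at most $C(D+D')$.

There is another path from $z_{i'}$ to $z_{k'}$, which follows the left side during $[i,k]$ and has $(R+W)$-cost at most $2E$. Its $\tilde R$-cost is nonnegative. By \eqref{Cobd}, the $(R+W)$-cost of $z$ on $[i',k']$ is at most $2E+C(D+D')$.
\end{proof}

\begin{lemma}\label{Pinch}
Let $S\in\G^2$ be $C^r$-persistent at $\omega$, with $\eps$ as in Definition \ref{Def}.
\begin{enumerate}
\item[(a)] In any tower, $\eps w_i^{r+1}\le C(w_j^2+w_{j'}^2)$ whenever $j\le i-2$ and $j'\ge i+2$.
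\item[(b)] The hull function is continuous.
\item[(c)] If $r=3$ and a tower has distortion at most $\Delta$ on $[i,k]$, then, with $E$ as in \eqref{Flank},
$$
\min\big(\m([s_i,s_k]),\ (s_k-s_i)^{-1}\big)\le C_{\eps,\Delta}E .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put a single bump of height $c\eps w_i^{r+1}$ in $I_i$. Apply Lemma \ref{Surgery} at its top, in the tower $I_j,\dots,I_{j'}$, with $k=i$, $i'=j+1$ and $k'=j'-1$. Then use \eqref{Jump}.

(b) A jump of $\phi$ gives a tube whose closed intervals are pairwise disjoint modulo $1$, so $w_j\to0$ as $|j|\to\infty$. Any finite piece of it becomes a tower after a slight enlargement. This contradicts (a).

(c) Choose $\chi\ge0$ in $C_c^\infty(0,1)$, equal to $1$ on $[\frac1{4\Delta},1-\frac1{4\Delta}]$. Put $W=c_\Delta\eps w_j^4\chi((x-x_j)/w_j)$ on $I_j$ for $i\le j\le k$, and $W=0$ elsewhere, so that $|W|_{C^4}\le\eps$. Let $z$ be the path of Lemma \ref{Surgery} issued from the midpoint of $I_i$. The points $g^{i-j}(z_j)\in I_i$ travel a total distance at most
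$$
\Delta w_i\sum_j\frac{|z_{j+1}-g(z_j)|}{w_{j+1}}\le C\Delta w_i\sqrt{E(s_k-s_i)} .
$$
If the right side exceeds $w_i/4$, we are done. Otherwise every $z_j$ lies where $\chi=1$, and Lemma \ref{Surgery} gives $c_\Delta\eps\sum w_j^4\le CE$.
\end{proof}

By (b), the positivity condition in the definition of a tower is now automatic. If $\rho=|q_n\omega-p_n|$, then any $q_{n+1}$ consecutive intervals of the tube
\begin{equation}\label{Std}
I_j=[\phi(\theta+j\omega),\ \phi(\theta+\rho+j\omega)]
\end{equation}
form a tower. Recall that $1/2\le\rho q_{n+1}\le1$. The mean of $w_0$ over $\theta$ is $\rho$.

\subsection{Proof of Theorem \ref{Thm3}}
Constants may now depend on $\eps$. Write $p/q=p_n/q_n$ with $n$ large, and $\rho=|q\omega-p|$. We construct a small potential that makes a periodic orbit strongly minimizing.

For real measures on $\T$, consider the Hilbert seminorm
$$
\|\nu\|^2=\sum_{0<|l|\le Lq}l^{-2}|\hat\nu(l)|^2,
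$$
where $L$ is a large absolute constant. If $U\subset\T$ is a union of at most $q$ arcs and $|U|\le1/2$, then
\begin{equation}\label{Arcs}
|U|\le C\|(1_U)'\| .
\end{equation}
To see this, let $f$ be the Fej\'er mean of $1_U$ of order $Lq$, and let $V$ be the set of points at distance at least $1/(8q)$ from $U$. Then $|V|\ge1/4$, and $\int_Vf\le|U|/8$ if $L$ is large. Thus $|U|/8\le\big\|f-|U|\big\|_{L^2}\le C\|(1_U)'\|$.

For a sequence with $z_{j+q}=z_j+p$, put $\nu_z=\sum_{0\le j<q}\delta_{z_j}$, and compute costs over one period. Let $\sigma=c\eps q^{-r-1}$. Among such sequences, let $z^*$ minimize
$$
\sum R(z_j,z_{j+1})-\sigma\|\nu_z\|^2;
$$
a minimizer exists by \eqref{Rquad}. Define $W(x)=-2\sigma\langle\nu_{z^*},\delta_x\rangle$. Since $|\hat\nu_{z^*}|\le q$, we have $|W|_{C^{r+1}}\le\eps/2$ if $c$ is small. So $S+W$ has an $\omega$-circle and is itself $C^r$-persistent, with constant $\eps/2$. By the choice of $z^*$ and by \eqref{Cobd},
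\begin{equation}\label{Stiff}
\sigma\|\nu_z-\nu_{z^*}\|^2
\le\sum(R+W)(z_j,z_{j+1})-\sum(R+W)(z^*_j,z^*_{j+1})
\le\sum\tilde R(z_j,z_{j+1}).
\end{equation}

Let $y_j$ be an orbit of $\tilde g$, and let $I_j$ be the interval between $y_j$ and $y_{j+q}-p$. This is a tube of type \eqref{Std} for $S+W$. Choose the orbit so that $w_0\ge\rho$. The periodic extension of $y_j,\dots,y_{j+q-1}$ has $\tilde R$-cost at most $Cw_j^2$; call its measure $\nu_j$.

For $i<j$ in one tower, $\nu_j-\nu_i=\pm(1_U)'$, where $U=\bigcup_{i\le l<j}I_l$ consists of at most $q$ arcs. By \eqref{Arcs} and \eqref{Stiff}, with $M=Cq^{(r+1)/2}$,
\begin{equation}\label{Decay}
\sum_{i\le l<j}w_l\le M(w_i+w_j)\qquad\text{if the left side is at most }1/2 .
\end{equation}

Let $t=\lfloor q_{n+1}/10\rfloor$. One of the index ranges $[2,2t+2]$ and $[2t+3,4t+3]$ has $\sum w_j\le1/2$. Let $l$ be its centre and $\Sigma_d=\sum_{|j-l|\le d}w_j$. By \eqref{Decay}, $\Sigma_{d-1}\le M(\Sigma_d-\Sigma_{d-1})$ for $1\le d\le t$. Hence $w_l\le(1+1/M)^{-t}$. The same argument gives such an index in $[-4t-3,-2]$. Lemma \ref{Pinch}(a) for $S+W$ now gives
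$$
\rho^{r+1}\le w_0^{r+1}\le Ce^{-t/M}.
$$
Thus $q_{n+1}\le CM\log q_{n+1}$, which implies the first assertion.

We return to the circle of $S$. In \eqref{Std} with any $\theta$, the tower $|j|<q_{n+1}/2$ contains an interval of length at most $C\rho$ with $j\le-2$, and another with $j\ge2$. By Lemma \ref{Pinch}(a),
$$
\phi(\theta+\rho)-\phi(\theta)\le C\rho^{2/(r+1)} .
$$
Since $\omega$ is Diophantine, consecutive values of $\rho$ are polynomially related. So $\phi$ is H\"older continuous.

Finally let $J$ be a short interval, and let $n$ be minimal with $q_n\ge10/|J|$. Take \eqref{Std} with $\rho=|q_{n+4}\omega-p_{n+4}|$ and $w_0\ge\rho$. Any $q_n$ consecutive points of an orbit of the rotation leave gaps of length at most $2/q_n$. Hence each of the ranges $2\le\pm j\le q_n+1$ contains an index with $I_j\subset\phi(J)+\Z$. Lemma \ref{Pinch}(a) gives $\rho^{r+1}\le C|\phi(J)|^2$. As $\rho$ is bounded below by a fixed power of $|J|$, the inverse $\phi^{-1}$ is H\"older continuous. \qed

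\subsection{A Scale-invariant Bound}
In the rest of this section, $S\in\G^4$ is $C^3$-persistent at $\omega$, and constants may depend on $\eps$.

\begin{proposition}\label{Main}
There is a constant $K$ such that, for every tower and every interval $Q$ with $3Q\subset[s_0,s_N]$,
$$
|Q|\,\m(Q)\le K .
$$
\end{proposition}

\begin{proof}
We will choose large integers $M$, $n$, $L$, in this order, and take $K=16L^2$. Suppose that $|Q|\m(Q)>K$.

\emph{Step 1: choice of scale.} Let $c_*=1/(4\Lambda)$. Divide $Q$ into $4L$ equal intervals. One of them, $B$, satisfies $|B|\m(B)\ge c_*$. If $LB$ contains an interval half as long as $B$ with the same property, replace $B$ by it, and repeat. The centres move by at most $|Q|/4$ in total, so $LB\subset3Q$ at every stage. The process stops because $\m(3Q)$ is finite.

Let $\sigma=|B|$ for the final interval. Every interval of length $\Lambda\sigma$ in $LB$ has mass at most $1/\sigma$. By Lemma \ref{Koebe}, the distortion is at most $C$ on every interval of length $\sigma$ in $\frac L2B$.

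Let $[i,k]$ be the set of indices with $s_j\in B$. Lemma \ref{Pinch}(c) gives a constant $\delta>0$, independent of $M,n,L$, such that
\begin{equation}\label{Contra}
E>\delta/\sigma\qquad\text{for every choice of }i',k'\text{ in \eqref{Flank}}.
\end{equation}
We contradict this by finding, on each side of $[i,k]$, two non-overlapping index intervals in the tower with steering cost at most $\delta/\sigma$. We treat the right side; the left is symmetric. Let $P$ be the part of $\frac L2B$ to the right of $B$.

\emph{Step 2: long steps.} The step $[s_k,s_{k+1}]$ has length at most $C\sigma$. If $i<k$, this follows by comparison with the preceding step. If $i=k$, it follows from $w_k^2\ge w_k^4\ge c_*/\sigma$.

Suppose some step meeting $P$ is longer than $M\sigma$, and let $[s_j,s_{j+1}]$ be the first such step. It and the next step have length at most $CM\sigma$, so both lie in $LB$ if $L$ is large. By \eqref{Jump}, each has steering cost at most $C/(M\sigma)$. This is less than $\delta/\sigma$ for large $M$.

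We may therefore assume that all steps meeting $P$ have length at most $M\sigma$. It suffices to find an index interval with steering cost at most $\delta/\sigma$ in each half of $P$.

\emph{Step 3: blocks.} If $L$ is large, each half contains consecutive half-open intervals $P_{-1},P_0,\dots,P_{4n+2}$ of length $3\Lambda M\sigma$. Suppose one of them has mass at most $1/(3M\sigma)$. Lemma \ref{Koebe} applies to its central part of length $3M\sigma$, and \eqref{Steer} gives steering cost at most $C/(M\sigma)$ there. This again suffices for large $M$. We now fix $M$, and let $\lesssim$ and $\asymp$ refer to constants depending on $M$.

In the remaining case, call the set of indices with $s_j\in P_a$ the $a$-th \emph{block}. Each block has mass $\gtrsim1/\sigma$ and intrinsic length $\asymp\sigma$. By Step 1 and the bi-Lipschitz property of $g$, the distortion on any two consecutive blocks is $\lesssim1$.

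Divide the first interval of block $-1$, and the first interval of block $4n+1$, into $n$ equal parts. The orbits of the division points cut the tower into at most $2n$ thinner towers, numbered $l=1,2,\dots$ from left to right. Let $h_a^l$ be the relative width of the $l$-th one at the beginning of block $a$, so that $\sum_lh_a^l=1$. On block $a$, the $l$-th tower has
$$
\text{mass}\gtrsim\frac{(h_a^l)^4}\sigma,\qquad
\text{intrinsic length}\asymp\frac\sigma{(h_a^l)^2},\qquad
\text{steering cost}\lesssim\frac{(h_a^l)^2}\sigma .
$$
On the first two and last two blocks, $h_a^l\lesssim1/n$. Apply Lemma \ref{Pinch}(c) to the $l$-th tower on block $a$, using these four blocks to bound $E$. We obtain
\begin{equation}\label{Equi}
h_a^l\lesssim n^{-1/2},\qquad1\le a\le4n .
\end{equation}

\emph{Step 4: slow crossing.} To steer a point to the right in the original tower, fix $0\le b<2n$ and cross the required part of the $l$-th thin tower during block $b+l$. The cost is $\lesssim\sigma^{-1}\sum_l(h_{b+l}^l)^2$. By \eqref{Equi}, the average of this bound over $b$ is at most
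$$
\frac1{2n\sigma}\sum_{a=1}^{4n}\sum_l(h_a^l)^2\lesssim\frac{n^{-1/2}}\sigma .
$$
To steer to the left, reverse the numbering of the thin towers. For large $n$, the steering cost over blocks $1,\dots,4n$ is therefore at most $\delta/\sigma$. This contradicts \eqref{Contra}.
\end{proof}

\subsection{Integrability and Arithmetic}

\begin{proposition}\label{Integr}
The hull function is absolutely continuous, and $\xi=\phi'$ satisfies $\int\xi^4\cdot\int\xi^{-2}\le C$.
\end{proposition}

\begin{proof}
Take the tower \eqref{Std} for $0\le j\le3m$, where $m=\lfloor(q_{n+1}-1)/3\rfloor$ is comparable to $1/\rho$. Let $T=s_{3m}$. Apply Proposition \ref{Main} to the intervals $[2^{-l-1}T,2^{-l}T]$, $l\ge1$, and to their reflections in $T/2$. Sum over those that meet $[s_m,s_{2m}]$. This gives
$$
\sum_{m\le j<2m}w_j^4\le4K\Big(\frac1{s_m}+\frac1{s_{3m}-s_{2m}}\Big).
$$
Let $\xi_\rho=(\phi(\cdot+\rho)-\phi)/\rho$. Let $A_1,A_2,A_3$ denote Birkhoff averages over the three thirds of the tower. For every $\theta$ we have shown that
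\begin{equation}\label{Muck}
A_2(\xi_\rho^4)\cdot\min\big(A_1(\xi_\rho^{-2}),A_3(\xi_\rho^{-2})\big)\le C .
\end{equation}
Since $\sum w_j\le1$, Jensen's inequality bounds the minimum below by $c$. Integrating in $\theta$ gives $\|\xi_\rho\|_{L^4}\le C$ along a sequence $\rho\to0$. Hence $\phi$ is absolutely continuous, $\xi\in L^4$, and $\xi_\rho\to\xi$ in $L^4$.

Replace $\xi_\rho^{-2}$ by $\min(\xi_\rho^{-2},M)$ in \eqref{Muck}. By the mean ergodic theorem, the three averages converge in $L^1$ to the corresponding integrals for $\xi$. Then let $M\to\infty$.
\end{proof}

\begin{proposition}\label{Const}
The number $\omega$ is of constant type.
\end{proposition}

\begin{proof}
Proposition \ref{Integr} applies uniformly to all $S+W$ with $|W|_{C^4}\le\eps/2$. Since $\int\tilde\xi^{-2}\ge1$, their hull functions satisfy $\int\tilde\xi^4\le C$.

Fix $p/q$ and let $J_l=\phi([l/q,(l+\frac12)/q])$ for $0\le l<q$. After translating $\phi$ we may assume $\sum|J_l|\ge1/2$. Also $\sum|J_l|^4\le Cq^{-3}$. Let $W$ consist of one bump in each $J_l$, attaining its maximum $c|J_l|^4$ on the middle half, with $|W|_{C^4}\le\eps/2$. Then $W\ge cq^{-4}$ on a set of measure at least $1/8$. By H\"older's inequality, the preimage of this set under $\tilde\phi$ has measure at least $c$. Thus $\ell\ge cq^{-4}$ in \eqref{Min}.

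For $0<\delta<1/2$, let $\eta$ commute with translation by $1/q$, and map $[0,\delta/q]$ and $[\delta/q,1/q]$ affinely onto the two halves of $[0,1/q]$. Then $\int W\circ\phi\circ\eta\le C\delta q^{-4}$. Moreover $\eta'\ge1/2$ and $|\eta_+-\eta-\omega|\le\delta^{-1}|\omega-p/q|$. Therefore
$$
\int R(\phi\circ\eta,\phi\circ\eta_+)\le C\int|\phi(\eta_+)-\phi(\eta+\omega)|^2\le C\delta^{-2}|\omega-p/q|^2\int\xi^2 .
$$
Using $\phi\circ\eta$ as a competitor in \eqref{Min}, we obtain
$$
cq^{-4}\le C\delta q^{-4}+C\delta^{-2}|\omega-p/q|^2 .
$$
A small fixed $\delta$ gives the claim.
\end{proof}

\section{Regularity of Invariant Circle}\label{Reg}
In this section $S\in\G^\infty$ has an $\omega$-circle $\Gamma$ whose hull function is absolutely continuous and satisfies \eqref{Crit}. Then $\xi=\phi'>0$ almost everywhere, so $\phi^{-1}$ is absolutely continuous as well. The functions
$$
m=\psi'\circ\phi,\qquad\lambda=g'\circ\phi=\xi_+/\xi,\qquad b=-\partial_1\partial_2S(\phi,\phi_+)
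$$
are therefore defined almost everywhere, and $m,\lambda^{\pm1},b^{\pm1}$ are bounded. Derivatives of $S$ are evaluated at $(\phi,\phi_+)$.

\subsection{Homological Equation for the Curvature}
Differentiating \eqref{EL} gives $\partial_1^2S=b\lambda-m$ and $\partial_2^2S=b/\lambda+m_+$. Hence, for $h\in L^2(\T)$,
\begin{equation}\label{Second}
\int D^2S\big[(h,h_+)^2\big]=\int b\,\xi\xi_+\Big(\frac{h_+}{\xi_+}-\frac h\xi\Big)^2 .
\end{equation}
If $\Gamma$ were smooth, $\kappa=\xi^3\psi''\circ\phi$ would solve the equation in the next lemma. We obtain a substitute from minimality alone.

\begin{lemma}\label{Curv}
Let $G=D^3S[(\xi,\xi_+)^3]$. There is a function $\kappa$ on $\T$ with $\kappa/\xi\in L^2$ and $\kappa_+-\kappa=G$.
\end{lemma}

\begin{proof}
Let $f\in L^\infty(\T)$ and $h=t\xi(1+tf)$. We have
$$
0\le\int R(\phi+h,\phi_++h_+)=\int\big(S(\phi+h,\phi_++h_+)-S(\phi,\phi_+)\big).
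$$
Expand to third order in $h$. The linear term vanishes by \eqref{EL}, and the quadratic term is given by \eqref{Second}. Since $(\xi f,\xi_+f_+)=f(\xi,\xi_+)+(0,\xi_+(f_+-f))$, we find, as $t\to0$,
$$
0\le\frac{t^3}6\int G+\frac{t^4}2\int Gf+Ct^4\int\big(\xi^2(f_+-f)^2+\xi^4\big)+o(t^4).
$$
Thus $\int G=0$, and the coefficient of $t^4$ is nonnegative. Replace $f$ by its real multiples and optimize. This gives
$$
\Big|\int Gf\Big|\le C\|\xi\|_{L^4}^2\|\xi(f_+-f)\|_{L^2}.
$$
By the Riesz representation theorem, there is $\nu\in L^2$ with $\int Gf=\int\nu\xi(f_+-f)$ for all bounded $f$. Take $\kappa=-(\nu\xi)_-$.
\end{proof}

Since $1/\xi\in L^2$, we may still add a constant to $\kappa$. For any such choice,
\begin{equation}\label{Theta}
K:=1+|\kappa|+\xi^3\qquad\text{satisfies}\qquad\Theta:=K^2/\xi^2\in L^1(\T).
\end{equation}
Note that $\Theta\ge\max(1,\xi,\xi^4,\xi^{-2})$ and $|\kappa_+|\le CK$.

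\subsection{Convergence to the Linear Twist}
Fix $\theta_0$. A subscript $j$ denotes evaluation at $\theta_0+j\omega$. For $\rho>0$, define charts of the universal cover of the cylinder by
$$
\Phi_j(X,P)=\Big(\phi_j+\rho\xi_jX,\ \ \psi(\phi_j)+\rho\, m_j\xi_jX+\frac{\rho^2}{\xi_j}\big(P+\tfrac12\kappa_jX^2\big)\Big).
$$
They all have Jacobian $\rho^3$. Put $\bar a=\int(b\xi\xi_+)^{-1}\in(0,\infty)$.

\begin{proposition}\label{Limit}
For a suitable choice of the constant in $\kappa$, the following holds for almost every $\theta_0$. If $\rho\to0$ and $j\rho\to t\in\R$, then $\Phi_j^{-1}F^j\Phi_0$ converges in $C^\infty_{\rm loc}(\R^2)$ to
$$
(X,P)\mapsto(X+t\bar aP,\ P).
$$
Moreover $\Phi_0^{-1}(\Gamma)$ is the graph of a function that tends to zero in the Lipschitz norm on compact sets.
\end{proposition}

\begin{proof}
\emph{Step 1: one iterate.} Use the affine coordinates $x=\phi_j+s$, $p=\psi(\phi_j)+m_js+\zeta$, and the corresponding ones at time $j+1$. We omit $j$. Then $F$ has the form
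\begin{align*}
s'&=\lambda s+b^{-1}\zeta+c_1s^2+O(|s\zeta|+\zeta^2+|s|^3),\\
\zeta'&=\lambda^{-1}\zeta+c_2s^2+c_3s\zeta+c_4s^3+O(\zeta^2+s^2|\zeta|+s^4).
\end{align*}
The $c_i$ are bounded functions on $\T$. Each remainder is a sum of the indicated monomials, multiplied by functions whose derivatives are locally bounded, uniformly in $j$.

For a parametrized curve $(x,p)$ with image $(y,p')$, the generating relations give
$$
(\dot y\ddot p'-\ddot y\dot p')-(\dot x\ddot p-\ddot x\dot p)=D^3S\big[(\dot x,\dot y)^3\big].
$$
Applied to the line $\zeta=0$, this shows that $G=2\lambda c_2\xi^3$.

Put $s=\rho\xi X$ and $\zeta=\rho^2Y/\xi$, where $Y=P+\frac12\kappa X^2$. Let $(X,P)$ range over a bounded set, so that $Y=O(K)$, and suppose $\rho\Theta\le1$. Substitution gives
\begin{align*}
X'&=X+\rho\Big(\frac Y{b\xi\xi_+}+\frac{c_1\xi}\lambda X^2\Big)+O(\rho^2\Theta^2/K),\\
Y'&=Y+\tfrac12GX^2+\rho\lambda\big(c_3\xi XY+c_4\xi^4X^3\big)+O(\rho^2\Theta^2).
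\end{align*}
Indeed, the two remainders are bounded by constant multiples of
$$
\rho^2(K/\xi+\rho K^2/\xi^3+\xi^2)\qquad\text{and}\qquad\rho^2(K^2/\xi+K\xi^2+\xi^5).
$$
The terms linear in $\rho$ are $O(\rho\Theta/K)$ and $O(\rho\Theta)$ respectively. In $P'=Y'-\frac12\kappa_+X'^2$, the term $\frac12GX^2$ cancels by Lemma \ref{Curv}. Hence
\begin{equation}\label{OneStep}
\Phi_{j+1}^{-1}F\Phi_j=\mathrm{id}+\rho Z_j+O(\rho^2\Theta_j^2),\qquad
Z=\big(aP+e_1X^2,\ e_2XP+e_3X^3\big).
\end{equation}
This holds in every $C^k$ norm on bounded sets. The coefficients of $Z$ are $O(\Theta)$, with $a=(b\xi\xi_+)^{-1}$ and $e_1=\frac12a\kappa+c_1\xi/\lambda$. Choose the constant in $\kappa$ so that $\int e_1=0$.

\emph{Step 2: averaging.} By \eqref{Theta} and Birkhoff's theorem, for almost every $\theta_0$ and every $T$,
$$
\sum_{|j|\le T/\rho}\rho\Theta_j=O(1),\qquad\max_{|j|\le T/\rho}\rho\Theta_j\to0 .
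$$
So the remainders in \eqref{OneStep} sum to $o(1)$. Let $\bar Z$ be the mean of $Z$. Over the window $t\le j\rho<t+\delta$, the composition of the maps \eqref{OneStep} is $\mathrm{id}+\delta\bar Z+O(\delta^2)+o(1)$ in every $C^k$ norm on bounded sets. This is Euler's scheme for $\bar Z$. Let $\rho\to0$ and then $\delta\to0$. We conclude that $\Phi_j^{-1}F^j\Phi_0$ converges in $C^\infty_{\rm loc}$ to the time-$t$ flow of $\bar Z$, wherever that flow is defined. The same holds for negative times. The limit preserves area, so $\int e_2=-2\int e_1=0$. Therefore
$$
\bar Z=(\bar aP,\ \bar e_3X^3).
$$

\emph{Step 3: identification of the limit.} By Egorov's theorem there is a set $\Omega$ of positive measure on which
$$
\frac{\phi(\theta+h)-\phi(\theta)}{h\,\xi(\theta)}\to1\qquad\text{uniformly as }h\to0 .
$$
We may assume that this limit holds at $\theta_0$, and that the orbit of $\theta_0$ visits $\Omega$ with positive frequency.

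Consider points of $\Phi_0^{-1}(\Gamma)$ converging to some $(X,P)$ along a sequence $\rho\to0$. Their hull parameters are $\theta_0+\rho h$ with $h\to X$. Whenever $\theta_0+j\omega\in\Omega$, their $j$-th iterates have abscissa $X+o(1)$ in the chart $\Phi_j$. The corresponding times $j\rho$ become dense. So the orbit of $\bar Z$ through $(X,P)$ has constant abscissa, which forces $P=0$ and $\bar e_3X^3=0$.

The curves $\Phi_0^{-1}(\Gamma)$ are continuous graphs through the origin, and all their finite limit points lie on $\{P=0\}$. They therefore converge to this axis locally uniformly. It follows that $\bar e_3=0$, which proves the first assertion.

Finally, take two points of such a graph in a fixed compact set, with difference $(\delta X,\delta P)$. Their order is preserved by all iterates. By $C^1$ convergence at times $\pm T$, the two numbers
$$
\delta X\pm T\bar a\,\delta P+o(|\delta X|+|\delta P|)
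$$
have the sign of $\delta X$. Hence $|\delta P|\le2|\delta X|/(T\bar a)$ for small $\rho$. Since $T$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorems \ref{Thm1} and \ref{Thm2}}

\begin{proof}[Proof of Theorem \ref{Thm2}]
A KAM circle clearly satisfies \eqref{Crit}. For the converse, restrict $n$ to a sequence along which $\alpha_n$ satisfies \eqref{Dio}. Translations are continuous in $L^1$. After passing to a subsequence, we may therefore choose $\theta_0$ as in Proposition \ref{Limit} so that $\xi_{q_{n-1}}$ and $\xi_{q_n}$ tend to $\xi_0=\phi'(\theta_0)$.

Take $\rho=|q_{n-1}\omega-p_{n-1}|$, and rescale $P$ so that $\bar a=1$. We assume $q_{n-1}\omega-p_{n-1}>0$. The other sign is reduced to this one by the change $(X,P)\mapsto(-X,-P)$.

Let $T(x,p)=(x+1,p)$, and let $(p,q)$ be $(p_{n-1},q_{n-1})$ or $(p_n,q_n)$. By the form of the charts,
$$
\Phi_0^{-1}T^{-p}\Phi_q(X,P)=\big(X_*+\mu X,\ P/\mu+\Pi(X)\big).
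$$
Here $\mu=\xi_q/\xi_0\to1$, $X_*=(q\omega-p)/\rho+o(1)$, and $\Pi$ is a polynomial of degree at most two. This map sends $\Phi_q^{-1}(\Gamma)$ to $\Phi_0^{-1}(\Gamma)$. Since $q\rho\le1$, both curves converge to $\{P=0\}$ by Proposition \ref{Limit}. Hence $\Pi\to0$.

Let $A_n$ and $B_n$ be the maps $\Phi_0^{-1}T^{-p}F^q\Phi_0$ for the two choices of $(p,q)$. They commute and preserve area. With $t_n'=q_{n-1}\rho$ and $t_n=q_n\rho$, we have shown that, in $C^\infty_{\rm loc}$,
$$
A_n=(X+1+t_n'P,\ P)+o(1),\qquad B_n=(X-\alpha_n+t_nP,\ P)+o(1).
$$
Recall that $t_n+\alpha_nt_n'=1$. In the coordinates $(Y,Q)=(X,P)/(1+t_n'P)$, on $|Q|\le1/3$, these formulas become
$$
A_n=(Y+1,\ Q)+o(1),\qquad B_n=(Y-\alpha_n+Q,\ Q)+o(1).
$$

Let $U(Y,Q)=(Y+1,Q)$. Define $\Psi_n$ to be the identity near $Y=0$ and $A_nU^{-1}$ near $Y=1$. Interpolate with a fixed cutoff, and extend by the rule $\Psi_nU=A_n\Psi_n$. Then $\Psi_n\to\mathrm{id}$ in $C^\infty$ on $[-10,10]\times[-\frac14,\frac14]$. The map $\Psi_n^{-1}B_n\Psi_n$ commutes with $U$, so it defines an embedding
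$$
\hat B_n:\T\times[-\tfrac15,\tfrac15]\to\T\times\R,\qquad\hat B_n=(Y-\alpha_n+Q,\ Q)+o(1)\quad\text{in }C^\infty .
$$
It preserves the smooth area form induced by $dX\wedge dP$.

By the Lipschitz convergence in Proposition \ref{Limit}, $\Gamma$ gives an invariant graph $\hat\Gamma$ of $\hat B_n$ close to $Q=0$. The rescaled hull parameter conjugates the dynamics on $\hat\Gamma$ to the translation by $-\alpha_n$. An area-preserving map with an essential invariant curve has zero flux, so $\hat B_n$ has the intersection property.

For large $n$, (K1) gives a smooth invariant graph on which $\hat B_n$ is smoothly conjugate to the translation by $-\alpha_n$. Suppose it were disjoint from $\hat\Gamma$. By the twist condition, one of the two induced circle maps would lie strictly above the other. This is impossible for equal irrational rotation numbers. So the two graphs meet, and they coincide because both are minimal.

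Conjugacies to an irrational rotation are unique up to translation. Hence $\theta\mapsto(\phi(\theta),\psi(\phi(\theta)))$ is a smooth immersion near $\theta_0$. By invariance it is a smooth immersion everywhere. As $\psi$ is Lipschitz, $\phi'$ does not vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Assume (i). By Propositions \ref{Integr} and \ref{Const}, $\omega$ is of constant type and every $\omega$-circle of $S$ satisfies \eqref{Crit}. By Theorem \ref{Thm2} every such circle is a KAM circle, which gives (ii). The implication (ii)$\Rightarrow$(iii) is proved in Appendix \ref{App}, and (iii)$\Rightarrow$(i) is immediate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The elements of $\G^4$ with an $\omega$-circle form a closed set. The complement of its boundary is therefore open and dense, and Theorem \ref{Thm1} applies at its smooth interior points. If $S\in\G^\infty$ has an $\omega$-circle that is not a KAM circle, the preceding proof shows that (i) fails. Having no $\omega$-circle is an open condition, so the destroying potentials can be replaced by trigonometric polynomials.
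\end{proof}

\subsection{Miscellaneous}
Theorem \ref{Thm2} is also a breakdown criterion. Let $\omega$ be recurrent Diophantine. Suppose a smooth family $S_t$ has a KAM circle of rotation number $\omega$ for $t<t_*$ but not for $t=t_*$. Then
$$
\|\phi_t'\|_{L^4}+\|1/\phi_t'\|_{L^2}\to\infty\qquad\text{as }t\uparrow t_* .
$$
Otherwise a limit circle would satisfy \eqref{Crit}, by weak lower semicontinuity. Thus breakdown is already visible in the first derivative of the hull function. When $\omega$ is of constant type, Corollary \ref{Cor} adds that arbitrarily $C^3$-small kicks remove the circle of $S_{t_*}$. In this sense KAM continuation stops only at the true boundary of existence.

We have not proved that $C^r$-persistence with $r>3$ implies smoothness. Such perturbations detect $\sum w_j^{r+1}$, while Lemma \ref{Koebe} requires $\sum w_j^4$, and the two agree only for $r=3$. Our arguments also rely on the order of orbits on a circle, so they do not apply to tori of higher dimension.

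\appendix
\section{Persistence of KAM Circles under $C^3$ Perturbations}\label{App}
We prove (ii)$\Rightarrow$(iii) of Theorem \ref{Thm1}. Near an integrable map this is Herman's theorem \cite{H2}, and the estimate below follows his idea. Theorem \ref{Thm2} allows us to conclude by the continuity method.

\begin{lemma}\label{Lac}
Let $\omega$ be of constant type, let $\varphi\in C^\infty(\T)$ have mean zero, and put $\chi=\varphi_+-\varphi$. Then $\|\varphi\|_{L^q}\le C_\omega\sqrt q\,\|\chi'\|_{L^{8/5}}$ for all $q\ge2$.
\end{lemma}

\begin{proof}
Let $p=8/5$, and let $\Delta_j$ be the projection on the frequencies $2^j\le|l|<2^{j+1}$. The corresponding points $l\omega$ are $c2^{-j}$-separated from each other and from $0$ modulo $1$. Hence $\sum|l(e^{2\pi il\omega}-1)|^{-p}\le C_\omega$ over each such block. The H\"older and Hausdorff--Young inequalities give
$$
\beta_j:=\sum_{2^j\le l<2^{j+1}}|\hat\varphi(l)|\le C_\omega\|\Delta_j\chi'\|_{L^p}.
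$$
Since $1<p\le2$, the Littlewood--Paley and Minkowski inequalities give $\sum\beta_j^2\le C_\omega\|\chi'\|_{L^p}^2$.

In each block with $\beta_j\ne0$, choose a random frequency $l_j=l$ with probability $|\hat\varphi(l)|/\beta_j$. This expresses the positive-frequency part of $\varphi$ as an average of series $\sum c_je^{2\pi il_j\theta}$ with $|c_j|=\beta_j$. Each is a sum of two lacunary series with ratio at least $2$. Its $L^q$ norm is therefore at most $C\sqrt q\,(\sum\beta_j^2)^{1/2}$ by Zygmund's inequality \cite[Chapter V]{Zy}. Negative frequencies are treated in the same way.
\end{proof}

Let $\phi$ be the hull function of the KAM circle of $S$. Let $W(x,y)$ be smooth and invariant under $(x,y)\mapsto(x+1,y+1)$, with all derivatives bounded and $|W|_{C^4}$ small. If $S+W$ has a KAM circle of rotation number $\omega$, then $\eta=\phi^{-1}\circ\tilde\phi$ is a hull function for
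$$
\Sigma(x,y)=(R+W)(\phi(x),\phi(y)).
$$
Only the strip $|y-x-\omega|\le1$ is relevant, and there the derivatives of $\Sigma$ up to order four are uniformly bounded. Constants may now depend on $\phi$. Write $\xi=\eta'$ and $\mathcal N=\|\xi\|_{L^8}+\|1/\xi\|_{L^8}$.

\medskip
\noindent\emph{Claim. If $|W|_{C^4}$ is small enough, then $\mathcal N\le4$ implies $\mathcal N\le3$.}
\medskip

Let $z=(\eta,\eta_+)$ and $\chi=\log(\xi_+/\xi)$. Differentiate the Euler--Lagrange equation for $\eta$ twice, multiply by $\eta''$ and integrate. This gives
$$
\int D^2\Sigma[z'',z'']+\int D^3\Sigma[z',z',z'']=0 .
$$
Use \eqref{Second} in the first term and integrate the second by parts. We obtain
\begin{equation}\label{Herman}
\int b\,\xi\xi_+(\chi')^2=\frac13\int D^4\Sigma\big[(\xi,\xi_+)^4\big],\qquad b=-\partial_1\partial_2\Sigma .
\end{equation}

Consider a sequence $W\to0$ in $C^4$ with $\mathcal N\le4$. Then $\eta$ and $\eta^{-1}$ are equicontinuous. By \eqref{Herman},
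$$
\|\chi'\|_{L^{8/5}}\le\|\xi\chi'\|_{L^2}\|1/\xi\|_{L^8}\le C .
$$
So the maps $f=\eta_+\circ\eta^{-1}$ have equicontinuous derivatives $f'=e^{\chi\circ\eta^{-1}}$. By \eqref{Min}, with $\phi$ as competitor, $\int|\eta_+-\eta-\omega|^2\le C|W|_{C^0}$. Hence $f\to\mathrm{id}+\omega$ uniformly, and therefore in $C^1$.

Now $R(\phi(x),\phi(y))$ vanishes on the line $y=x+\omega$, and so does its fourth derivative along this line. The integrand on the right of \eqref{Herman} is thus $o(1)\xi^4$, uniformly in $\theta$. Consequently $\|\chi'\|_{L^{8/5}}\to0$. Apply Lemma \ref{Lac} to $\varphi=\log\xi-\int\log\xi$ and sum the exponential series. We find $e^{\pm\varphi}\to1$ in $L^8$. Since $\int\xi=1$, it follows that $\mathcal N\to2$. This proves the claim.

For small $W$, consider the set of $t\in[0,1]$ such that $S+tW$ has a KAM circle of rotation number $\omega$ with $\mathcal N\le3$. It contains $0$. It is open by (K2) and the claim. It is closed because a limit circle has $\mathcal N\le3$ by weak lower semicontinuity, and is therefore a KAM circle by Theorem \ref{Thm2}. Thus $S+W$ has an $\omega$-circle. A general $C^4$-small perturbation is handled by mollification and the closedness noted in Subsection \ref{Reduced}. \qed

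\begin{thebibliography}{FHL}

\bibitem[AS]{AS} T. Alazard and C. Shao, \emph{KAM via standard fixed point theorems}, arXiv preprint, December 2023.

\bibitem[AK]{AK} A. Avila and R. Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006).

\bibitem[Bo]{Bo} J.-B. Bost, \emph{Tores invariants des syst\`emes dynamiques hamiltoniens}, Ast\'erisque 133--134 (1986).

\bibitem[CL]{CL} R. Calleja and R. de la Llave, \emph{A numerically accessible criterion for the breakdown of quasi-periodic solutions and its rigorous justification}, Nonlinearity 23 (2010).

\bibitem[CW]{CW} C.-Q. Cheng and L. Wang, \emph{Destruction of Lagrangian torus for positive definite Hamiltonian systems}, Geom. Funct. Anal. 23 (2013).

\bibitem[FHL]{FHL} J.-Ll. Figueras, A. Haro and A. Luque, \emph{Rigorous computer-assisted application of KAM theory: a modern approach}, Found. Comput. Math. 17 (2017).

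\bibitem[Fo]{Fo} G. Forni, \emph{Analytic destruction of invariant circles}, Ergodic Theory Dynam. Systems 14 (1994).

\bibitem[Gr]{Gr} J. M. Greene, \emph{A method for determining a stochastic transition}, J. Math. Phys. 20 (1979).

\bibitem[H1]{H1} M. R. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, Vol. 1, Ast\'erisque 103--104 (1983).

\bibitem[H2]{H2} M. R. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau}, Vol. 2, Ast\'erisque 144 (1986).

\bibitem[KO]{KO} Y. Katznelson and D. Ornstein, \emph{A new method for twist theorems}, J. Anal. Math. 60 (1993).

\bibitem[LW]{LW} Y. Liu and L. Wang, \emph{Moser's twist theorem revisited}, arXiv:2502.10969.

\bibitem[Mac]{Mac} R. S. MacKay, \emph{A renormalisation approach to invariant circles in area-preserving maps}, Physica D 7 (1983).

\bibitem[MP]{MP} R. S. MacKay and I. C. Percival, \emph{Converse KAM: theory and practice}, Comm. Math. Phys. 98 (1985).

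\bibitem[MY]{MY} S. Marmi and J.-C. Yoccoz, \emph{Some open problems related to small divisors}, in Dynamical Systems and Small Divisors, Lecture Notes in Math. 1784, Springer, 2002.

\bibitem[Ma]{Ma} J. N. Mather, \emph{Destruction of invariant circles}, Ergodic Theory Dynam. Systems 8$^*$ (1988), 199--214.

\bibitem[MF]{MF} J. N. Mather and G. Forni, \emph{Action minimizing orbits in Hamiltonian systems}, in Lecture Notes in Math. 1589, Springer, 1994.

\bibitem[Mo]{Mo} J. Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962).

\bibitem[Ru]{Ru} H. R\"ussmann, \emph{On the existence of invariant curves of twist mappings of an annulus}, in Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[SZ]{SZ} D. Salamon and E. Zehnder, \emph{KAM theory in configuration space}, Comment. Math. Helv. 64 (1989).

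\bibitem[Wa]{Wa} L. Wang, \emph{Quantitative destruction and persistence of Lagrangian torus in Hamiltonian systems}, arXiv:2312.01695.

\bibitem[Zy]{Zy} A. Zygmund, \emph{Trigonometric Series}, second edition, Cambridge University Press, 1959.

\end{thebibliography}
\end{document}
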